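# Moduli spaces of projective bundles of even rank on a very general curve are not stably rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a very general complex curve of genus at least $5$, and let $r$ be even. We prove that no component of the moduli space of $\mathrm{PGL}_r$-bundles on $X$ is stably rational, and that the stable birational type varies with $X$. The same holds for $\mathrm{PSp}_{2m}$ and $\mathrm{PSO}_{2m}$ with $m\ge 3$ odd. For framed bundles, stable irrationality holds from genus $4$ on.

## 1. Introduction

Let $X$ be a smooth projective complex curve of genus $g\ge 2$, let $G$ be a semisimple group, and let $d\in\pi_1(G)$. Write $M_G^d(X)$ for the moduli space of semistable $G$-bundles of type $d$. It is a unirational projective variety.

For $g\ge3$, Torelli theorems show that the *isomorphism* class of such a space remembers $X$. See [BH2] for $G$-bundles, and Biswas–Gómez–Muñoz [BGM1] for framed vector bundles. The basic *birational* questions are whether these spaces are rational and, if they are not, whether their function fields depend on $X$.

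The known results all point towards rationality.

* The moduli space $SU_X(r,\xi)$ of vector bundles with determinant $\xi$ is rational when $\gcd(r,\deg\xi)=1$ (King–Schofield [KS], after Tyurin and Newstead).
* Moduli spaces of framed vector bundles with fixed determinant are rational [BGM2]. So are many spaces of decorated bundles [Ho], and certain spaces of twisted symplectic bundles [BH1].
* The unramified Brauer group of $M^d_{\mathrm{PGL}_r}(X)$ vanishes, so there is no Artin–Mumford obstruction, and this space is rational for $(g,r,d)=(2,2,0)$ (Biswas–Hogadi–Holla [BHH]).

To my knowledge, none of the complex varieties $M^d_G(X)$ was known to be irrational.

From now on, $G$ is one of the groups
$$\mathrm{PGL}_r\ \ (r\text{ even}),\qquad \mathrm{PSp}_{2m},\ \ \mathrm{PSO}_{2m}\ \ (m\ge3\text{ odd}).$$
These are the adjoint groups of types $A$, $C$, $D$ and odd rank. The first example is $\mathrm{PGL}_2=\mathrm{SO}_3$. For $x\in X$, let $N^d_G(X,x)$ be the moduli space of stable $G$-bundles of type $d$ with a framing, that is, a trivialization of the fibre at $x$.

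**Theorem A.** *Let $X$ be a very general complex curve of genus $g$, and let $d\in\pi_1(G)$.*

1. *If $g\ge5$, then $M^d_G(X)$ is neither stably rational nor retract rational.*
2. *If $g\geq4$, the same holds for $N^d_G(X,x)$, for every $x\in X$.*

*In both cases, a smooth projective model is not universally $\mathrm{CH}_0$-trivial.*

Here it suffices that the moduli point of $X$ lie on no proper subvariety of $\mathcal M_g$ defined over $\overline{\mathbb Q}$.

**Theorem B.** *Let $W$ be any complex variety. For a very general curve $X$ of genus $g\ge5$, the space $M^d_G(X)$ is not stably birational to $W$. In particular, for fixed $G,d,g$, these spaces have uncountably many stable birational types.*

Let $\mathcal M^\tau$ be the moduli space of framed vector bundles of rank $r$ and determinant $\xi$ studied in [BGM1], with $\tau$ small. The group $J[r]$ of $r$-torsion line bundles acts on $SU_X(r,\xi)$ and on $\mathcal M^\tau$ by tensor product. The quotients are birational to $M^d_{\mathrm{PGL}_r}(X)$ and $N^d_{\mathrm{PGL}_r}(X,x)$, where $d=\deg \xi \bmod r$. Theorem A therefore gives the following.

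**Corollary C.** *Let $r$ be even and $X$ very general. Then $SU_X(r,\xi)/J[r]$ is not stably rational for $g\ge5$, and $\mathcal M^\tau/J[r]$ is not stably rational for $g\ge4$.*

The method does not decide the case of odd $r$. Nor does it decide the rationality of $SU_X(r,\xi)$ itself when $\gcd(r,\deg\xi)>1$.

**Idea of the proof.** We degenerate $X$ to a nodal curve whose dual graph contains $K_{3,3}$. Over a field of Puiseux series, a $G$-bundle gives a Brauer class of index at most $2$ on $X$. Its residues at the nodes form a flow on the graph, and our invariant is a cup product of these residues. Two properties of $K_{3,3}$ are used.

* It has no two disjoint circuits. This makes the invariant constant under rational equivalence (§3).
* It satisfies a parity relation, the one behind its non-planarity and the Mermin–Peres magic square [Me]. This produces a bundle with nonzero invariant (§§4–5).

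The use of degenerations and zero-cycles follows Voisin [Vo] and Colliot-Thélène–Pirutka [CTP], although we never construct a degeneration of the moduli space. The linear algebra in §4 is of the kind used by Saltman [Sa] and Bogomolov [Bo] for Noether's problem. Theorem B is analogous to a theorem of Shinder on hypersurfaces [Sh].

## 2. Preliminaries

### 2.1. Fields and Brauer classes

All fields contain $\mathbb C$, and we identify $\mu_n$ with $\mathbb Z/n$ using $e^{2\pi i/n}$. Thus $H^1(E,\mathbb Z/n)=E^*/E^{*n}$, with elements written $(f)$, and $H^2(E,\mathbb Z/n)=\mathrm{Br}(E)[n]$. For $n$ even, reduction of coefficients modulo $2$ corresponds to multiplication by $n/2$ in $\mathrm{Br}(E)$.

Cohomology is étale, with coefficients $\mathbb Z/2$ unless stated otherwise. Products are cup products. Since $-1$ is a square, $a\cdot a=0$ for $a\in H^1(E)$.

We use the following standard facts; see [GS] for background.

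**(B1)** $H^i(E((z)))=H^i(E)\oplus H^{i-1}(E)\cdot(z)$.

**(B2)** Let $b\in H^2(E)$ and $0\ne\lambda\in H^1(E)$. If $b+\lambda\cdot(z)$ has index at most $2$ over $E((z))$, then $b\in\lambda\cdot H^1(E)$. Indeed, by Nakayama's formula this index is twice the index of $b$ over the quadratic extension defined by $\lambda$.

**(B3)** Let $R$ be a local domain and $b\in\mathrm{Br}(R)$. If $R$ is henselian, the index of $b$ over the fraction field divides its index over the residue field. If $R$ is a discrete valuation ring, the reverse divisibility holds.

**(B4)** On a smooth curve over a field, a central simple algebra over the function field with unramified class extends to an Azumaya algebra, namely a maximal order.

A *Puiseux field* is a field of the form
$$F_\kappa=\bigcup_{N\geq 1}\kappa((t^{1/N})).$$
It is henselian, with value group $\mathbb Q$ and residue field $\kappa$. Its finite extensions are the fields $F_{\kappa'}$ with $\kappa'/\kappa$ finite. We therefore identify the Galois cohomology of $F_\kappa$ with that of $\kappa$. Every Puiseux field contains the algebraically closed field
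$$k=F_{\mathbb C}.$$

### 2.2. The Brauer class of a bundle

The group $\pi_1(G)$ is cyclic, of order $r$, $2$ or $4$ respectively. **Let $n$ be the largest power of $2$ dividing this order.**

The connected double cover of $G$ is $\mathrm{SL}_r/\mu_{r/2}$, $\mathrm{Sp}_{2m}$ or $\mathrm{SO}_{2m}$. For a $G$-bundle $\mathcal P$ on a scheme $S$, let $w(\mathcal P)\in H^2(S)$ be the obstruction to lifting $\mathcal P$ to this cover.

**Lemma 2.1.** *If $S$ is the spectrum of a field, then $w(\mathcal P)$ has index at most $2$.*

*Proof.* The index is a power of $2$, so it suffices to show that it divides a number congruent to $2$ modulo $4$. For $\mathrm{PSp}_{2m}$ and $\mathrm{PSO}_{2m}$, the class is represented by an algebra of degree $2m$.

For $\mathrm{PGL}_r$, the class is $(r/2)[D]$ with $\deg D=r$, so it is a multiple of $(n/2)[D]$. The projective representation $\Lambda^{n/2}\mathbb C^r$ shows that $(n/2)[D]$ is represented by an algebra of degree $\binom r{n/2}$. Adding $n/2$ and $r-n/2$ in base $2$ produces exactly one carry. By Kummer's theorem, $\binom r{n/2}\equiv2 \pmod 4$. ∎

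### 2.3. The degenerate curve

Let $g\ge4$. Start with the complete bipartite graph $K_{3,3}$, and let $e_{ij}$ be the edge from the $i$-th "row" vertex to the $j$-th "column" vertex. At one vertex attach $g-4$ bridges, each ending in a new vertex that carries a loop. Call the resulting graph $\Gamma$. If $g\ge5$, fix one oriented loop $\ell$.

A *flow* with values in an abelian group is an antisymmetric function on oriented edges whose sum over the edges leaving each vertex is zero. Flows on $\Gamma$ vanish on the bridges, so they restrict to flows on $K_{3,3}$. A flow on $K_{3,3}$ is a $3\times3$ matrix with zero row and column sums.

Let $X_0$ be a stable complex curve with rational components and dual graph $\Gamma$. It has genus $g$. Write $X_v\cong\mathbb P^1$ for the normalization of the component indexed by $v$.

Take an étale chart of the stack of stable curves at $X_0$. For its local parameters, substitute elements of $t\,\mathbb C[[t]]$ that are algebraically independent over $\mathbb C$. This gives a stable curve $\mathcal X$ over $\mathbb C[[t]]$ with special fibre $X_0$, whose generic fibre maps to the generic point of $\mathcal M_{g,\mathbb C}$.

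**Until the last step of §6, $X$ denotes the smooth curve $\mathcal X_k$, and $x\in X(k)$ is arbitrary.**

Let $F=F_\kappa$. Each vertex $v$ defines a valuation on $F(X)$ with value group $\mathbb Q$ and residue field $\kappa(X_v)$. Restriction to the henselization gives a ring homomorphism
$$\mathrm{sp}_v:H^*(F(X),\mathbb Z/n)\longrightarrow H^*(\kappa(X_v),\mathbb Z/n).$$
An oriented edge $e$ leaving $v$ is a point of $X_v$. Choose a uniformizer $s_e\in\mathbb C(X_v)$ there. Completing at this point gives
$$\mathrm{res}_e:H^*(F(X),\mathbb Z/n)\longrightarrow H^*(\kappa((s_e)),\mathbb Z/n).$$
These maps commute with extension of $\kappa$. For $L\in H^1(X,\mathbb Z/n)$, define $L(e)\in\mathbb Z/n$ by $\mathrm{res}_e(L)=L(e)\,(s_e)$. This is the value of $L$ on the vanishing cycle at $e$.

We use the standard description of the cohomology of a semistable curve [SGA7, Exp. IX, §12]:

> The class $\mathrm{sp}_v(L)$ is unramified away from the nodes. The function $e\mapsto L(e)$ is a flow, and every $\mathbb Z/n$-valued flow arises in this way.

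All of this holds equally with coefficients $\mathbb Z/2$.

### 2.4. The flow of a cohomology class

Let $S$ be a $k$-scheme and $w\in H^2(X\times S)$. By the Künneth formula,
$$w=A+\sum_i\xi_i\cdot L_i+w',$$
where $A\in H^2(S)$, $\xi_i\in H^1(S)$, the $L_i$ form a basis of $H^1(X)$, and $w'\in H^0(S)\otimes H^2(X)$. The class $A=A(w)$ is the restriction of $w$ to $\{x\}\times S$. Put
$$\delta_e(w)=\sum_iL_i(e)\,\xi_i .$$
This is a flow with values in $H^1(S)$, functorial in $S$. We abbreviate $\delta_{e_{ij}}$ to $\delta_{ij}$.

The group $H^2(X)$ maps to zero in $H^2(k(X))$. So if $S$ is the spectrum of a Puiseux field, then
$$\mathrm{res}_e(w)=A(w)+\delta_e(w)\cdot(s_e).\tag{1}$$
In this case the flow depends only on the Brauer class of $w$ at the generic point.

Our invariants are
$$\alpha_2(w)=\delta_{11}\cdot\delta_{22}\in H^2(S),\qquad \alpha_3(w)=\delta_{11}\cdot\delta_{22}\cdot\delta_\ell\in H^3(S),$$
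the second being defined when $g\ge5$.

## 3. Invariance under rational equivalence

**Lemma 3.1.** *Let $F$ be a Puiseux field and $E=F((z))$. Let $w\in H^2(X_E)$ have index at most $2$ over $E(X)$.*

1. *If $g\ge5$, then $\alpha_3(w)$ lies in the subgroup $H^3(F)$ of $H^3(E)$.*
2. *If $A(w)=0$, then $\alpha_2(w)$ lies in $H^2(F)$.*

*Proof.* By (B1) and the Künneth formula,
$$w=w_0+\lambda\cdot(z),\qquad \lambda=\chi+L,$$
with $w_0\in H^2(X_F)$, $\chi\in H^1(F)$ and $L\in H^1(X)$. Write $A=A(w)$ and $\delta_e=\delta_e(w)$. Then
$$A=A(w_0)+\chi\cdot(z),\qquad \delta_e=\delta_e(w_0)+L(e)\,(z).$$
If $\lambda=0$, then $w$ comes from $X_F$ and there is nothing to prove. Assume $\lambda\ne0$. We show that the classes in question vanish.

The class $\lambda$ is nonzero in $H^1(F(X))$, and $E(X)\subset F(X)((z))$. By (B2), we have $w_0=\lambda\cdot f$ in $H^2(F(X))$ for some $f\in H^1(F(X))$. Write
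$$\mathrm{res}_e(f)=c_e+y_e\,(s_e),\qquad c_e\in H^1(F),\quad y_e\in\mathbb Z/2.$$
By (1),
$$A(w_0)+\delta_e(w_0)\cdot(s_e)=\big(\chi+L(e)(s_e)\big)\cdot\big(c_e+y_e(s_e)\big).$$
Hence $A(w_0)=\chi\cdot c_e$ and $\delta_e(w_0)=y_e\chi+L(e)c_e$. Putting $b_e=c_e+(z)$, we obtain, for every edge $e$,
$$A=\chi\cdot b_e,\qquad \delta_e=y_e\chi+L(e)\,b_e .$$
This has three consequences:

* (a) $A\cdot\delta_e=0$ for every $e$;
* (b) if $L(e)=0$, then $\delta_e\in\{0,\chi\}$;
* (c) if $L(e)=1$, then $\chi\cdot\delta_e=A$.

Let $C$ be the set of edges of $K_{3,3}$ with $L(e)=1$. Since $K_{3,3}$ is trivalent, $C$ is a union of vertex-disjoint circuits. There are only six vertices, and each circuit has at least four. So $C$ is empty or is a single circuit.

If $C$ is empty, then $\alpha_2(w)=0$ by (b). Otherwise choose $e_0\in C$. By (b), the flow $\delta$ modulo $\chi$ on $K_{3,3}$ is supported on $C$, so it is constant along $C$. Thus $\delta_{11}$ and $\delta_{22}$ lie in the span of $\chi$ and $\delta_{e_0}$. Using (c), we find in both cases that
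$$\alpha_2(w)\in\{0,A\}.$$
Hence $\alpha_2(w)=0$ if $A=0$, and $\alpha_3(w)=0$ by (a). ∎

We treat two cases together.

* **Unframed case.** Here $g\ge5$, $j=3$, and $\mathfrak B$ is the stack of $G$-bundles of type $d$ on $X$.
* **Framed case.** Here $g\ge4$, $j=2$, and $\mathfrak B$ is the stack of such bundles with a framing at $x$.

In both cases $\mathfrak B$ is a smooth irreducible algebraic stack over $k$. Since $G$ is adjoint, stable bundles with no nontrivial automorphisms form a dense open substack [BH3, §2]. So $\mathfrak B$ has a dense open substack $U$ that is a smooth variety, and is also an open subset of $M^d_G(X)$, respectively $N^d_G(X,x)$.

Let $\mathcal P$ be the universal bundle on $X\times U$, and put
$$\alpha=\alpha_j(w(\mathcal P))\in H^j(U).$$
In the framed case $A(w(\mathcal P))=0$.

**Proposition 3.2.** *Let $Y$ be a smooth projective $k$-variety, $V\subset Y$ a dense open subset, and $\rho:V\to U$ a morphism. Let $F$ be a Puiseux field. Then the homomorphism*
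$$Z_0(V_F)\longrightarrow H^j(F),\qquad [p]\longmapsto \mathrm{cor}_{F(p)/F}\,\alpha(\rho(p)),$$
*vanishes on cycles that are rationally equivalent to zero on $Y_F$.*

*Proof.* We use the moving lemma on smooth projective varieties, in the form that also moves rational equivalences [Le, Part I, Ch. II, §3.5]. It shows that such a cycle is a sum of cycles $\varphi_*\mathrm{div}(f)$ of the following kind. Here $C$ is a smooth projective connected $F$-curve, $f\in F(C)^*$, and $\varphi:C\to Y_F$ sends the generic point and the support of $\mathrm{div}(f)$ into $V_F$.

Let $\alpha_C\in H^j(F(C))$ be the pullback of $\alpha$. The completion of $F(C)$ at a closed point $p$ is $F(p)((z))$, and $F(p)$ is a Puiseux field. By Lemmas 2.1 and 3.1, $\alpha_C$ is unramified at every $p$, including the points that do not map into $V_F$.

The residue of $(f)\cdot\alpha_C$ at $p$ is therefore $\mathrm{ord}_p(f)\,\alpha_C(p)$. The reciprocity law on $C$ [Ro, §2] gives
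$$\sum_p\mathrm{ord}_p(f)\,\mathrm{cor}_{F(p)/F}\,\alpha_C(p)=0,$$
as required. ∎

## 4. The magic square

For each vertex $v$ of $K_{3,3}$, let $e_v,e_v'$ be the first two edges in its row or column, oriented away from $v$. A bar denotes reduction modulo $2$.

**Proposition 4.1.** *There are a field $\kappa_0$ and a flow $\theta$ on $K_{3,3}$, with values in $H^1(\kappa_0,\mathbb Z/n)$, with the following properties.*

1. *For every vertex $v$, the class*
$$B_v=\theta(e_v)\cdot(s)+\theta(e'_v)\cdot(1-s)\in \mathrm{Br}(\kappa_0(s))$$
*has index dividing $n$.*
2. *$\bar\theta_{11}\cdot\bar\theta_{22}\neq0$ in $H^2(\kappa_0)$.*

### 4.1. The parity relation

Let $H\cong(\mathbb Z/n)^4$ be the group of $\mathbb Z/n$-valued flows on $K_{3,3}$. Its elements are the matrices
$$\begin{pmatrix}a&b&-a-b\\ c&d&-c-d\\ -a-c&-b-d&a+b+c+d\end{pmatrix}.$$
In this section $a,b,c,d$ denote these four coordinates on $H$.

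Let $\pi_v:H\to(\mathbb Z/n)^2$ be the surjection $h\mapsto(h(e_v),h(e_v'))$. Put $\omega_v(h,h')=\det(\pi_vh,\pi_vh')$. The six alternating forms $\omega_v$ are
$$a\wedge b,\quad c\wedge d,\quad (a+c)\wedge(b+d),\quad a\wedge c,\quad b\wedge d,\quad (a+b)\wedge(c+d).$$
In each of them, the coefficients of $a\wedge d$ and $b\wedge c$ have even sum. Therefore
$$a\wedge d\ \text{ is not a linear combination of the }\omega_v\text{ modulo }2.\tag{2}$$

**The case $n=2$.** This case covers $\mathrm{PGL}_2$ and has a short proof. Take the entries $\theta_{11},\theta_{12},\theta_{21},\theta_{22}$ to be the classes of four independent variables. Their six pairwise products are linearly independent in the Brauer group of the rational function field.

Let $\kappa_0$ be the function field of the product of the six conics with classes $\theta(e_v)\cdot\theta(e_v')$. By Amitsur's theorem, the kernel of the map on Brauer groups is generated by these six classes. So (2) gives property 2. Property 1 follows from the identity
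$$(y)\cdot(s)+(y')\cdot(1-s)=\big(y(1-s)\big)\cdot\big(s/y'\big)+(y)\cdot(y').$$

The rest of this section proves the proposition for every $n$.

### 4.2. Equivariant bundles on the Fermat curve

Put $\zeta=e^{2\pi i/n}$. Let $\Phi\to\mathbb P^1$ be the cover with function field $\mathbb C(s^{1/n},(1-s)^{1/n})$. Its Galois group is $\Delta=(\mathbb Z/n)^2$. The inertia groups over $0,1,\infty$ are generated by $(1,0)$, $(0,1)$, $(1,1)$. Identify the character group $\Lambda$ of $\Delta$ with $(\mathbb Z/n)^2$ by the standard pairing.

Call a $\Delta$-equivariant vector bundle $(\mathcal E,\varrho)$ of rank $n$ on $\Phi$ *regular* if, at each ramification point, the inertia group acts on the fibre by the regular representation.

Taking the invariant direct image identifies regular bundles with rank $n$ bundles $\mathcal E_0$ on $\mathbb P^1$ carrying full flags at $0,1,\infty$ [Bi]. The degrees are related by
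$$\deg\mathcal E=n^2\deg\mathcal E_0+3n^2(n-1)/2.\tag{3}$$
In particular, regular bundles of a given degree form a smooth irreducible stack. The group $\Lambda$ acts on it by $(\mathcal E,\varrho)\mapsto(\mathcal E,\lambda\varrho)$.

**Lemma 4.2.** *There are semistable regular bundles $\mathcal E_{+1}$ and $\mathcal E_{-1}$ of the same degree with the following property. For $\varepsilon=\pm1$ and $\lambda\in\Lambda$, there are isomorphisms $\phi_\lambda:(\mathcal E_\varepsilon,\varrho)\to(\mathcal E_\varepsilon,\lambda\varrho)$ whose underlying bundle automorphisms satisfy*
$$[\phi_\lambda,\phi_{\lambda'}]=\zeta^{\varepsilon\det(\lambda,\lambda')}.$$

*Proof.* Choose $S,T\in \mathrm{GL}_n(\mathbb C)$ with $S^n=T^n=1$ and $ST=\zeta^\varepsilon TS$. Then $R(i,j)=S^iT^j$ is a projective representation of $\Delta$, and
$$[R(\gamma),R(\gamma')]=\zeta^{\varepsilon\det(\gamma,\gamma')}.$$
By Tsen's theorem, $H^2(\Delta,\mathbb C(\Phi)^*)=0$. So $\Delta$ has a semilinear projective action on $\mathbb C(\Phi)$ whose cocycle is inverse to that of $R$. The sum of the translates of $\mathcal O_\Phi$ under this action is an invariant line bundle $\mathcal L$. The bundle $\mathcal E_\varepsilon=\mathbb C^n\otimes\mathcal L$ is then $\Delta$-equivariant and semistable.

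For $\lambda=(\lambda_1,\lambda_2)$, put $\phi_\lambda=R(\varepsilon\lambda_2,-\varepsilon\lambda_1)\otimes1$. Then
$$\phi_\lambda\,\varrho(\gamma)\,\phi_\lambda^{-1}=\lambda(\gamma)\varrho(\gamma),$$
and the commutators are as stated.

Let $\gamma$ generate an inertia group, and choose $\lambda$ with $\lambda(\gamma)=\zeta$. On the fibre at a fixed point, $\varrho(\gamma)$ is conjugate to $\zeta\varrho(\gamma)$. So every $n$-th root of unity occurs once as an eigenvalue, and $\mathcal E_\varepsilon$ is regular.

By (3), the two degrees are congruent modulo $n^2$. The reduced fibre over $0$ is an invariant divisor of degree $n$. Twisting by it changes $\deg\mathcal E_\varepsilon$ by $n^2$ and preserves all the properties above. So we can make the degrees equal. ∎

### 4.3. Proof of Proposition 4.1

Let $\mathfrak M$ be the stack of semistable regular bundles of the degree given by Lemma 4.2. It is smooth, irreducible and of finite type. Let $H$ act on $\mathfrak M^6=\prod_v\mathfrak M$ through the maps $\pi_v:H\to\Lambda$, and put
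$$\mathfrak S=[\mathfrak M^6/H].$$
For $N\gg0$, the spaces $\mathbb C[H]\oplus\bigoplus_vH^0(\Phi,\mathcal E_v(N))$ form a vector bundle on $\mathfrak S$ on which all stabilizers act faithfully. Its frame bundle $Z$ is therefore an integral algebraic space. Moreover, $Z$ is a dense open substack of the total space $\mathfrak W$ of a vector bundle over $\mathfrak S$.

Let $\kappa_0$ be the function field of $Z$. The map $\mathrm{Spec}\,\kappa_0\to\mathfrak S\to BH$ defines an $H$-torsor. Its class is a flow $\theta$ with values in $H^1(\kappa_0,\mathbb Z/n)$.

*Property 1.* Let $T_v$ be the $\Lambda$-torsor over $\kappa_0$ induced by $\pi_v$. Our point of $\mathfrak S$ gives a rank $n$ bundle on $\Phi\times T_v$ with lifts of the actions of $\Delta$ and $\Lambda$. These lifts commute up to the pairing $\Lambda\times\Delta\to\mu_n$.

The generic endomorphism algebra of this bundle descends along the generically étale $(\Delta\times\Lambda)$-cover $\Phi\times T_v\to\mathbb P^1_{\kappa_0}$. The result is a central simple $\kappa_0(s)$-algebra of degree $n$. Up to sign, its class is the cup product of the classes of the two covers under this pairing, which is $B_v$.

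*Property 2.* Let $\widetilde H$ be the central extension of $H$ by $\mu_2$ with cocycle $(-1)^{a(h)d(h')}$. Its commutator pairing is $(-1)^{a\wedge d}$. The stack $\widetilde{\mathfrak S}=[\mathfrak M^6/\widetilde H]$ is a $\mu_2$-gerbe over $\mathfrak S$, whose class over $\kappa_0$ is $\bar\theta_{11}\cdot\bar\theta_{22}$.

Suppose this class is zero. Then the gerbe is trivial over a dense open substack of $\mathfrak W$. There it carries a line bundle on which $\mu_2$ acts by the sign character. This line bundle extends to the smooth stack $\mathfrak W\times_{\mathfrak S}\widetilde{\mathfrak S}$: take a coherent extension and then its double dual. Restricting to the zero section gives a line bundle $\mathcal N$ on $\widetilde{\mathfrak S}$ on which $\mu_2$ acts by the sign character.

The scalar automorphisms of the $v$-th bundle act on $\mathcal N$ with some weight $q_v\in\mathbb Z$. By connectedness, this weight is the same at every point.

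Choose signs $\varepsilon_v$ and consider the point $(\mathcal E_{\varepsilon_v})_v$. For $h\in H$, a lift of $h$ to $\widetilde H$, together with the maps $\phi_{\pi_vh}$, defines an automorphism of this point. Commutators of automorphisms act trivially on the fibre of $\mathcal N$. By Lemma 4.2 this gives the identity of $\mathbb Z/n$-valued forms
$$\frac n2\,(a\wedge d)+\sum_v\varepsilon_vq_v\,\omega_v=0 .$$
This holds for all choices of signs. Changing one sign gives $2q_v\omega_v=0$. Since $\omega_v$ takes the value $1$, each $q_v$ is divisible by $n/2$. Dividing the identity by $n/2$ expresses $a\wedge d$ as a combination of the $\omega_v$ modulo $2$. This contradicts (2). ∎

## 5. A bundle with nonzero invariant

Take $\kappa_0$ and $\theta$ from Proposition 4.1. Put
$$\kappa=\kappa_0((u)),\qquad F=F_\kappa .$$
If $g\geq 5$, extend $\theta$ to a flow on $\Gamma$ by setting $\theta(\ell)=(u)$, and $\theta=0$ on the bridges and the other loops. By §2.3, there are finitely many classes $a_i\in H^1(\kappa,\mathbb Z/n)$ and $L_i\in H^1(X,\mathbb Z/n)$ with $\theta(e)=\sum_iL_i(e)a_i$. Define
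$$\beta=\sum_ia_i\cdot L_i\in H^2(X_F,\mathbb Z/n).$$
Then $\beta$ vanishes at $x$, and
$$\mathrm{res}_e(\beta)=\theta(e)\cdot(s_e).\tag{4}$$

To bound the index of $\beta$ we use the following theorem of Harbater–Hartmann–Krashen [HHK, Theorem 9.12].

> Let $\mathcal Y$ be a normal connected projective curve over a complete discrete valuation ring, with function field $K$. For each point $P$ of the closed fibre, closed or not, let $K_P$ be the fraction field of $\widehat{\mathcal O}_{\mathcal Y,P}$. Then the index of a class in $\mathrm{Br}(K)$ is the least common multiple of its indices over the fields $K_P$.

**Lemma 5.1.** *The index of $\beta$ over $F(X)$ divides $n$.*

*Proof.* After replacing $t$ by a root, we may assume that the $L_i$ are defined over $\mathbb C((t))$. Now replace $t$ by its $n$-th root. By Abhyankar's lemma, the $L_i$ become unramified along the components of the special fibre. By purity, they extend to the complement of the nodes in $\mathcal X$.

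We apply the theorem to $\mathcal Y=\mathcal X_{\kappa[[t]]}$. There are three kinds of points $P$.

*Generic points of components.* By (B3), it suffices to bound the index of $\mathrm{sp}_v(\beta)$. A class in $H^1(\mathbb C(s),\mathbb Z/n)$ is determined by its residues. If $v\in K_{3,3}$, choose the coordinate $s$ on $X_v$ so that $e_v$, $e_v'$ and the third edge of $K_{3,3}$ at $v$ lie at $0,1,\infty$. Then $\mathrm{sp}_v(\beta)=B_v$, whose index divides $n$. At the other vertices, $\mathrm{sp}_v(\beta)$ is $0$ or $(u)\cdot(s)$, for a suitable coordinate $s$.

*Smooth closed points.* The class $\beta$ extends over $P$, and its value there is a specialization of $\mathrm{sp}_v(\beta)$. The two parts of (B3) show that its index over $K_P$ divides $n$.

*Nodes.* The complete local ring of $\mathcal X$ at a node is $\mathbb C[[s,s',t]]/(ss'-t^N)$, with $n\mid N$. Its punctured spectrum has fundamental group $\mu_N$, and the universal cover is obtained by adjoining $s^{1/N}$. So each $L_i$ restricts there to a multiple of $(s)$. Over $K_P$, the class $\beta$ is therefore a single symbol, and its index divides $n$. ∎

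**Lemma 5.2.** *For every $d\in\pi_1(G)$ there is a $G$-bundle $\mathcal P_0$ on $X_F$ of type $d$, trivial at $x$, with $\delta_e(w(\mathcal P_0))=\bar\theta(e)$ for all $e$.*

*Proof.* By (1) and (4), the last condition holds if the Brauer class of $w(\mathcal P_0)$ is $(n/2)\beta$. We first construct such a bundle, trivial at $x$, without prescribing its type.

*The group $\mathrm{PGL}_r$.* By Lemma 5.1 and (B4), $\beta$ is represented by an Azumaya algebra of degree $r$ on $X_F$. It is split at $x$. For the corresponding $\mathrm{PGL}_r$-bundle, the Brauer class of $w$ is $(r/2)\beta=(n/2)\beta$.

*The group $\mathrm{PSp}_{2m}$.* Here $n=2$. Take the $\mathrm{PGL}_2$-bundle just constructed. Extend its structure group using the diagonal map $\mathrm{SL}_2\to \mathrm{Sp}_{2m}$, which is an isomorphism on centres.

*The group $\mathrm{PSO}_{2m}$.* Here $n=4$. Take the $\mathrm{PGL}_4$-bundle constructed above, and let $\mathcal G$ be the $\mu_4$-gerbe of its lifts to $\mathrm{SL}_4$. This gerbe carries a rank $4$ bundle $\mathcal V_4$ of weight $1$ with trivial determinant. The class $2\beta$ has index at most $2$ by Lemma 2.1. By (B4), the gerbe therefore also carries a rank $2$ bundle $\mathcal V_2$ of weight $2$. Now
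$$\Lambda^2\mathcal V_4\oplus(\mathcal V_2\oplus\mathcal V_2^\vee)^{\oplus(m-3)/2}$$
is an $\mathrm{SO}_{2m}$-bundle on $\mathcal G$, on which a generator of $\mu_4$ acts by $-1$. It induces a $\mathrm{PSO}_{2m}$-bundle on $X_F$ for which $w$ has Brauer class $2\beta$. This bundle is trivial at $x$, because $\mathcal G$ has an $F$-point over $x$ and $H^1(F,\mathrm{SL}_4\times \mathrm{GL}_2)$ is trivial.

*The type.* In each case the bundle is trivial on the formal disc at $x$. Reglue it there by a cocharacter of $G$, evaluated at a local parameter. This changes the type by the class of the cocharacter, which can be any element of $\pi_1(G)$. The new bundle is still trivial at $x$ and has the same generic fibre. ∎

**Proposition 5.3.** *Every dense open subset $U'\subset U$ has an $F$-point $P$ with*
$$\alpha(P)=\begin{cases}\bar\theta_{11}\cdot\bar\theta_{22}\cdot(u)&\text{in the unframed case},\\[2pt] \bar\theta_{11}\cdot\bar\theta_{22}&\text{in the framed case}.\end{cases}$$
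*In particular, $\alpha(P)\ne0$.*

*Proof.* Lemma 5.2 gives a point of $\mathfrak B(F)$. By [LMB, Théorème 6.3], it lifts to an $F$-point $z_0$ of a scheme $Z$ with a smooth morphism $Z\to\mathfrak B_F$. Let $w\in H^2(X\times Z)$ be the class of the corresponding family of bundles.

The finitely many classes $\delta_e(w)-\bar\theta(e)\in H^1(Z)$ vanish at $z_0$. Hence the fibre product of the corresponding double covers has an $F$-point over $z_0$. Replace $Z$ by the connected component of this cover through that point. Then $\delta_e(w)=\bar\theta(e)$ on all of $Z$.

The field $F$ is henselian for a nontrivial valuation. So a smooth connected $F$-variety with an $F$-point has a Zariski dense set of $F$-points. The preimage of $U'$ in $Z$ is open, and it is nonempty because smooth morphisms are open and $\mathfrak B_F$ is irreducible. Any $F$-point of this preimage gives the required $P$.

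Finally, $\alpha(P)\neq 0$ by Proposition 4.1 and (B1). ∎

## 6. Proofs of the theorems

We first prove both theorems for the curve $X$ over $k$.

**Theorem A over $k$.** Let $Y$ be a smooth projective compactification of $U$. Take $P\in U(F)$ from Proposition 5.3, and take any $P_0\in U(k)$. Then $\alpha(P)\ne0$, while $\alpha(P_0)=0$ because $k$ is algebraically closed.

By Proposition 3.2, the degree zero cycle $P-P_0$ is nonzero in $\mathrm{CH}_0(Y_F)$. So $Y$ is not universally $\mathrm{CH}_0$-trivial. It is therefore not retract rational [CTP, Lemme 1.5], and hence not stably rational.

The last two conclusions do not need the moving lemma. If a dense open subset $U'\subset U$ were a retract of an open subset of affine space, then a line would give a rational curve over $F$ through any two points of $U'(F)$. By Lemma 3.1, the pullback of $\alpha$ is unramified on $\mathbb P^1_F$, hence constant. This contradicts Proposition 5.3.

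**Theorem B over $k$.** Suppose that $M^d_G(X)$ is stably birational to $W_k$, where $W$ is a complex variety. We may assume that $W$ is smooth and projective. The moduli space is unirational, since by uniformization [DS] it is dominated by a Schubert variety in the affine Grassmannian. Hence $W$ is rationally connected.

After multiplying $W$ by a projective space, we may assume that $W_k$ is birational to $U\times\mathbb P^b$ for some $b$. We obtain a dense open subset $V\subset W_k$, a morphism $\rho:V\to U$, and a section $\sigma$ of $\rho$ over a dense open subset $U'\subset U$. Take $P\in U'(F)$ from Proposition 5.3.

We use a theorem of Kollár [Ko, Theorem 2]. For a smooth proper scheme over a henselian discrete valuation ring, with perfect residue field and separably rationally connected special fibre, specialization on $\mathrm{CH}_0$ is an isomorphism. Apply this to the constant families with fibre $W$ over $\kappa_0[[u]]$ and over each $\kappa[[t^{1/N}]]$. It follows that the base change maps
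$$\mathrm{CH}_0(W_{\kappa_0})\longrightarrow \mathrm{CH}_0(W_\kappa)\longrightarrow \mathrm{CH}_0(W_F)$$
are isomorphisms.

Put $F_0=F_{\kappa_0}\subset F$. Then $\sigma(P)$ is rationally equivalent to the base change of a zero-cycle on $W_{F_0}$. We may move this cycle into $V_{F_0}$. By Proposition 3.2, $\alpha(P)$ then lies in the image of $H^3(F_0)\to H^3(F)$.

Under our identifications, this image is the subgroup $H^3(\kappa_0)$ of $H^3(\kappa_0((u)))$. But $\alpha(P)=\bar\theta_{11}\cdot\bar\theta_{22}\cdot(u)$ has nonzero residue at $u=0$. This is a contradiction.

**Passage to very general complex curves.** Let $k_1\subset\mathbb C$ be a countable algebraically closed subfield over which $W$ is defined. For Theorem A, take $k_1=\overline{\mathbb Q}$. Let $X'$ be a complex curve whose moduli point lies on no proper closed subvariety of $\mathcal M_g$ defined over $k_1$.

The curves $X$ and $X'$ give embeddings of the function field $k_1(\mathcal M_g)$ into $k$ and into $\mathbb C$. Both fields are algebraically closed, and both have transcendence degree $2^{\aleph_0}$ over this countable field. So there is a $k_1$-isomorphism $k\cong\mathbb C$ carrying $X$ to $X'$.

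This isomorphism carries the moduli spaces of $X$ to those of $X'$, the set $X(k)$ onto $X'(\mathbb C)$, and $W_k$ to $W$. All the properties considered are invariant under isomorphisms of the ground field. Theorems A and B follow. ∎
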